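\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{On absolutely continuous spectrum for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

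\begin{abstract}
Let $\Gamma$ be a hyperbolic group. We consider self-adjoint $\Gamma$-periodic operators, such as the adjacency operator of a Cayley graph or the Laplacian of the universal cover of a closed negatively curved manifold. We prove that, outside a closed set of measure zero, the spectrum is purely absolutely continuous with real-analytic density.

It follows that the Cayley graphs of all non-elementary hyperbolic groups, and all such universal covers, have absolutely continuous spectrum. For a Cayley graph of a non-trivial torsion-free hyperbolic group it fills the whole spectrum. For the standard Cayley graph of a surface group of genus at least $3$ we show that there is no singular spectrum at all.

The proofs estimate the Green function in average over spheres, following the treatment of tempered matrix coefficients by Kazhdan and Yom Din.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
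\tableofcontents

\section{Introduction}

\subsection{}
In all that follows $\Gamma$ is a Gromov hyperbolic group with a fixed finite symmetric generating set $S$. In \S\ref{sec surface} it is a surface group. General notation is collected in \S\ref{ssec notation}.

\subsection{}
Periodic operators on $\mathbb Z^d$ are studied by the Fourier transform. On a tree, the Green function of a periodic operator is algebraic \cite{Ao,ABS}. In both cases the spectrum consists of absolutely continuous bands and eigenvalues. Some hypothesis on the group is needed for such a picture, since a Cayley graph of the lamplighter group has pure point spectrum \cite{GZ}. For a one-ended hyperbolic group neither tool is available, and one faces the following basic problem.

\begin{question}\label{q main}
Does the adjacency operator of a Cayley graph of a non-elementary hyperbolic group have absolutely continuous spectrum? Does the Laplacian of the universal cover of a closed negatively curved manifold?
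\end{question}

As far as we know, the first part was open even for the standard generators of a surface group, and the second part was open without a pinching assumption. We answer both affirmatively.

\subsection{}
The two settings are treated together. Fix a separable Hilbert space $\calK$ and put $\calH:=\ell^2(\Gamma;\calK)$. A bounded operator $T$ on $\calH$ which commutes with left translations has a kernel $t:\Gamma\to\calB(\calK)$, defined by $(T\psi)(x)=\sum_y t(x^{-1}y)\psi(y)$.

\begin{definition}
A \textbf{periodic operator} is a bounded self-adjoint operator $A$ on $\calH$ which commutes with left translations, and whose kernel $a$ satisfies
$$\sup_{g\in\Gamma}\ e^{N|g|}\,\|a(g)\|_{\HS}<+\infty\qquad\textnormal{for every }N>0.$$
For $z$ in the upper half-plane $\bbH$, the \textbf{Green function} $G_z$ is the kernel of $(A-z)^{-1}$.
\end{definition}

Every self-adjoint matrix over $\bbC[\Gamma]$ is an example. Our main result is the following.

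\begin{theorem}[see \S\ref{sec reduction}]\label{thm main}
Let $A$ be a periodic operator. There exists a closed subset $\Sigma\subset\bbR$ of Lebesgue measure zero such that:
\begin{enumerate}
\item The functions $z\mapsto G_z(g)$ continue holomorphically across $\bbR\smallsetminus\Sigma$. The spectrum of $A$ in $\bbR\smallsetminus\Sigma$ is purely absolutely continuous, and the spectral measures of finitely supported vectors have real-analytic densities there.
\item Every component of $\bbR\smallsetminus\Sigma$ is either disjoint from $\Spec(A)$ or contained in $\Spec_{\ac}(A)$. In particular, every interval of positive length in $\Spec(A)$ lies in $\Spec_{\ac}(A)$.
\end{enumerate}
\end{theorem}

\begin{corollary}[see \S\ref{ssec cayley}]\label{cor cayley}
Let $a\in\bbC[\Gamma]$ be self-adjoint, and let $A$ be the corresponding operator on $\ell^2(\Gamma)$.
\begin{enumerate}
\item If $\Gamma$ is torsion-free and $a$ is not a scalar, then $\Spec_{\ac}(A)=\Spec(A)$.
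\item Suppose that $\Gamma$ is non-elementary and that $a$ is a probability measure whose support generates $\Gamma$. Put $\rho:=\|A\|$. For some $\eta>0$ the interval $(\rho-\eta,\rho]$ lies in $\Spec(A)$, and the spectrum in it is purely absolutely continuous.
\end{enumerate}
\end{corollary}

\begin{corollary}[see \S\ref{ssec manifolds}]\label{cor manifolds}
Let $M$ be a closed Riemannian manifold of negative sectional curvature and $V$ a smooth real function on $M$. Let $H:=\Delta+V$ act on $L^2$ of the universal cover, where $\Delta\ge0$.
\begin{enumerate}
\item Outside a closed null set the spectrum of $H$ is purely absolutely continuous, and $\Spec_{\ac}(H)$ is the set of non-isolated points of $\Spec(H)$.
\item Suppose that $V=0$ and put $\lambda_0:=\min\Spec(H)$. For some $\eta>0$ the interval $[\lambda_0,\lambda_0+\eta)$ lies in $\Spec(H)$, and the spectrum in it is purely absolutely continuous.
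\end{enumerate}
\end{corollary}

\subsection{}
For most surface groups we can describe the spectrum completely.

\begin{theorem}[see \S\ref{sec surface}]\label{thm surface}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $\gamma\ge3$, with its standard generators, and let $A$ be the adjacency operator of the Cayley graph.
\begin{enumerate}
\item There exists $C>0$ such that for all $z\in\bbH$ and $r\ge1$ we have
$$\sum_{|g|\le r}|G_z(g)|^2\le C\cdot r.$$
\item The spectrum of $A$ is purely absolutely continuous. The spectral measure of $\delta_e$ has a continuous density, which is real-analytic away from finitely many points. On each side of such a point it has a convergent Puiseux expansion.
\end{enumerate}
\end{theorem}

\begin{remark}
In Theorem \ref{thm main} the set $\Sigma$ may contain eigenvalues. An example is the Laplacian on $1$-cochains of a surface group, which has a kernel. We do not prove that $\Sigma$ carries no singular continuous spectrum in general, and our proof of Theorem \ref{thm surface} does not cover genus $2$.
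\end{remark}

\begin{question}
Is it always possible to choose $\Sigma$ countable?
\end{question}

\subsection{}
The method comes from \cite{KYD}. Kazhdan and Yom Din observe that the pointwise size of a general matrix coefficient says little about the representation. They propose to measure instead its $L^2$-norm over large balls, which for a tempered representation is bounded polynomially and uniformly in the vectors \cite[\S6]{KYD}. For averages of this kind on discrete groups see also \cite{BG,BBP}.

The Green function is a matrix coefficient of the regular representation. Above the spectrum of a random walk it is positive, and it is controlled pointwise by Ancona's inequalities \cite{An,GL,Go,LL}. Their proofs rest on positivity, which is lost inside the spectrum. We show that an inequality of the same shape holds \emph{in average over spheres}, at every complex energy (Proposition \ref{prop Q}).

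This inequality makes the values of $G_z$ far from $e$ an analytic function of its values near $e$, as long as $G_z$ grows slowly in average. Thus $G_z$ lies on a finite-dimensional analytic set, which replaces the algebraic curve of the tree case. The uniform bound for tempered coefficients supplies the slow growth near almost every real energy.

\subsection{}
Let us indicate what else we borrow, and the other related results known to us. For hyperbolic groups, the uniform bound for tempered coefficients is the Haagerup inequality of Jolissaint and de la Harpe \cite{Jo,Ha}. We also use a commutator identity for the resolvent, which is standard in the theory of Schr\"odinger operators, and the conjugation trick of \cite{CT}.

In \S\ref{sec surface} we use a derivation with values in $\ell^2(\Gamma\times\Gamma)$. Deriving regularity of a spectral measure from such a derivation is an idea of Voiculescu \cite{Vo}, developed in \cite{CS,MSW}.

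Criteria for the existence of a continuous (not necessarily absolutely continuous) part in the spectrum of a graph are given in \cite{BSV}. For Hadamard manifolds, results on the spectral type under conditions on the curvature are given in \cite{DG,BMP}. The works \cite{GL,Go,LL} determine the leading singularity of the Green function at the edge of the spectrum.

\subsection{}\label{ssec notation}
We write $|g|$ for the word length, $d(x,y):=|x^{-1}y|$, and
$$(x|y)_m:=\tfrac12\big(d(m,x)+d(m,y)-d(x,y)\big).$$
The left regular representation is denoted by $\lambda$. The symbols $\|-\|$ and $\|-\|_{\HS}$ denote the operator and Hilbert--Schmidt norms. The kernel of a product of operators is the convolution $(f*h)(g)=\sum_yf(y)h(y^{-1}g)$, and $\delta$ is the kernel of the identity.

For $\sigma\ge0$, we let $\calE_\sigma$ be the Banach space of functions $f:\Gamma\to\calB(\calK)$ with
$$\|f\|_\sigma^2:=\sum_ge^{-\sigma|g|}\|f(g)\|^2<+\infty.$$
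Convolution with $a$, on either side, is bounded on each $\calE_\sigma$. We fix a small $0<\eps\le1$, which depends only on $(\Gamma,S)$ and is specified in \S\ref{ssec cutoff}, and put $\calE:=\calE_{\eps/2}$. The letter $C$ stands for positive constants which may depend on $\Gamma$, $S$ and $a$.

\section{Reduction of Theorem \ref{thm main} to two claims}\label{sec reduction}

In this section and the next three, $A$ is a periodic operator with kernel $a$.

\subsection{}
If $T$ is bounded and commutes with left translations, the kernel $b$ of $AT$ satisfies
$$\sum_g\|b(g)\|_{\HS}^2\le\|T\|^2\sum_g\|a(g)\|_{\HS}^2.$$
Indeed, the left side is the squared Hilbert--Schmidt norm of $\psi\mapsto(AT\psi)(e)$. Since $(A-z)^{-1}=z^{-1}A(A-z)^{-1}-z^{-1}$, it follows that $z\mapsto G_z$ is a holomorphic map $\bbH\to\calE_0$.

Suppose that $z\neq0$ and that $f\in\calE$ satisfies $a*f-zf=f*a-zf=\delta$, as $G_z$ does. Then
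\begin{equation}\label{eq afa}
f=z^{-2}(a*f*a-a)-z^{-1}\delta.
\end{equation}

Let $P(-)$ be the projection-valued spectral measure of $A$. For a Borel set $I\subset\bbR$ let $b_I$ be the kernel of $AP(I)$, and put
$$\tau(I):=\sum_g\|b_I(g)\|_{\HS}^2.$$
This is a finite positive measure. Indeed, it is the sum of the spectral measures of the vectors $A(\delta_e\otimes\xi)$, where $\xi$ runs over an orthonormal basis of $\calK$.

\subsection{}

\begin{definition}
A point $E\in\bbR$ is \textbf{regular} if there are an integer $N\ge1$ and a holomorphic map $\Psi$ from a disc around $0$ to $\calE$ such that $G_{E+t^N}=\Psi(t)$ for all small $t$ with $0<\arg t<\pi/N$.
\end{definition}

\begin{claim}\label{clm bounded}
We have $\liminf_{y\to0^+}\|G_{E+iy}\|_{\eps/4}<+\infty$ for Lebesgue-almost every $E\in\bbR$. This also holds for every $E\ne0$ such that $\int|t-E|^{-1}d\tau(t)<+\infty$.
\end{claim}

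\begin{claim}\label{clm regular}
Let $E\in\bbR\smallsetminus\{0\}$. Suppose that there is a sequence $z_j\to E$ in $\bbH$ with $\sup_j\|G_{z_j}\|_{\eps/4}<+\infty$. Then $E$ is regular.
\end{claim}

\begin{proof}[Proof (of Theorem \ref{thm main} given Claims \ref{clm bounded} and \ref{clm regular}).]
Let $\Sigma$ be the complement of the set of points which are regular with $N=1$. It is closed. If $E$ is regular, then all real points $E'\neq E$ close to $E$ lie outside $\Sigma$. Hence $\Sigma$ contains only countably many regular points. By the two claims almost every point is regular, so $\Sigma$ is null.

For a finitely supported $\psi\in\calH$ we have
$$\langle(A-z)^{-1}\psi,\psi\rangle=\sum_{x,y}\langle G_z(x^{-1}y)\psi(y),\psi(x)\rangle.$$
Near a regular point $E$ this is a holomorphic function of $(z-E)^{1/N}$. By the Stieltjes inversion formula, the spectral measure of $\psi$ near $E$ is absolutely continuous. Its density is continuous, and on each side of $E$ it is a convergent power series in $|t-E|^{1/N}$. It is real-analytic if $N=1$. As finitely supported vectors are dense, this proves (1). It also proves:
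\begin{equation}\label{eq regular ac}
\textnormal{the spectrum of $A$ is purely absolutely continuous near every regular point.}
\end{equation}

Let $J$ be a component of $\bbR\smallsetminus\Sigma$. If all these densities vanish on $J$, then $P(J)=0$. Otherwise one of them is positive on $J$ outside a discrete set, and $J\subset\Spec_{\ac}(A)$. Since $\Spec_{\ac}(A)$ is closed and $\Sigma$ has empty interior, (2) follows.
\end{proof}

\section{Growth in average at almost every energy}

In this section we prove Claim \ref{clm bounded}.

\subsection{}
The Haagerup inequality \cite{Jo,Ha} says that there are $C,p>0$ such that $\|\lambda(f)\|\le C(1+r)^p\|f\|_{\ell^2}$ whenever $f$ is supported in the ball of radius $r$. We dualize it, as is done in \cite[\S6]{KYD}.

\begin{lemma}\label{lem tempered}
For every $\beta\in\ell^2(\Gamma)$ we have $\sum_ge^{-\eps|g|/4}|\langle\lambda(g)\beta,\beta\rangle|^2\le C\|\beta\|^4$.
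\end{lemma}

\begin{proof}
Let $f$ be the restriction of $g\mapsto\overline{\langle\lambda(g)\beta,\beta\rangle}$ to the ball of radius $r$. Then
$$\|f\|_{\ell^2}^2=\langle\lambda(f)\beta,\beta\rangle\le C(1+r)^p\|f\|_{\ell^2}\|\beta\|^2.$$
So $\|f\|^2_{\ell^2}\le C(1+r)^{2p}\|\beta\|^4$. Multiply by $e^{-\eps r/4}$ and sum over $r$.
\end{proof}

\subsection{}

\begin{proof}[Proof (of Claim \ref{clm bounded}).]
Let $\mathcal F$ be the Hilbert space defined like $\calE_{\eps/4}$, but with Hilbert--Schmidt norms. Its norm dominates $\|-\|_{\eps/4}$.

Let $\kappa(I):=b_I*b_I$ be the kernel of $AP(I)A$, and put $\beta(g):=\|b_I(g)\|_{\HS}$. Since $AP(I)$ is self-adjoint, $\beta(g^{-1})=\beta(g)$. Therefore $\|\kappa(I)(g)\|_{\HS}\le\langle\lambda(g)\beta,\beta\rangle$, and Lemma \ref{lem tempered} gives
$$\|\kappa(I)\|_{\mathcal F}\le C\|\beta\|^2=C\tau(I).$$
Thus $\kappa$ is an $\mathcal F$-valued measure of bounded variation. By the spectral theorem
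$$a*G_z*a=T(z):=\int\frac{d\kappa(t)}{t-z}.$$
In view of \eqref{eq afa}, it is enough to bound $\|T(z)\|_{\mathcal F}$. We have $\|T(E+iy)\|_{\mathcal F}\le C\int|t-E|^{-1}d\tau(t)$, which gives the second assertion.

For $y>0$ let $\kappa_y$ be the Poisson integral of $\kappa$ at height $y$. Its norm in $L^1(\bbR;\mathcal F)$ is bounded independently of $y$. The function $T(\cdot+iy)$ is a fixed linear combination of $\kappa_y$ and its Hilbert transform. The Hilbert transform is of weak type $(1,1)$ on functions with values in a Hilbert space \cite[Chapter II, \S5]{St}. Hence, for all $y,R>0$,
$$\mathrm{Leb}\{E\ :\ \|T(E+iy)\|_{\mathcal F}>R\}\le C/R.$$
By Fatou's lemma, the set of $E$ for which $\|T(E+i/k)\|_{\mathcal F}\to+\infty$ as $k\to+\infty$ has measure at most $C/R$ for every $R$. So it is null.
\end{proof}

\section{A quadratic equation for the Green function}

In this section we construct a bilinear map $Q$ such that $G_z=Q(G_z,G_z)$ outside a fixed ball, and we estimate $Q$ in average over spheres. The map $Q$ does not depend on $z$.

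\subsection{}\label{ssec cutoff}
By hyperbolicity, if $\eps$ is small enough then for every $m\in\Gamma$ there is a symmetric function $\varrho_m$ on $\Gamma\times\Gamma$ which satisfies the triangle inequality and
$$\tfrac12e^{-\eps(x|y)_m}\le\varrho_m(x,y)\le e^{-\eps(x|y)_m}\qquad\textnormal{for all }x,y\in\Gamma.$$
This is the usual construction of a visual metric, carried out on the space itself \cite[Proposition 5.16]{Va}. The function $\varrho_m$ does not vanish on the diagonal. We fix such an $\eps$, and put $n_0:=2\lceil\eps^{-1}\log8\rceil$.

For each $g$ with $|g|\ge n_0$, choose a point $m_g$ on a geodesic from $e$ to $g$ with $|m_g|=\lfloor|g|/2\rfloor$.

\begin{lemma}\label{lem cutoff}
There exist $C,D>0$ and functions $\chi_g:\Gamma\to[0,1]$, for $|g|\ge n_0$, with $\chi_g(e)=0$ and $\chi_g(g)=1$, and with the following property. Put $m:=m_g$ and $c_g(w):=\max_{s\in S}|\chi_g(w)-\chi_g(ws)|$. Then
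$$c_g(w)\le Ce^{-\eps d(m,w)},$$
and $c_g(w)=0$ unless both $(e|w)_m\le D$ and $(g|w)_m\le D$.
\end{lemma}

\begin{proof}
Put $u:=\varrho_m(e,-)$ and $\chi_g:=\min\{1,\max\{0,8u-1\}\}$. We have $u(e)\le e^{-\eps|m|}\le1/8$. We have $u(g)\ge1/2$ because $(e|g)_m=0$. This gives the values at $e$ and $g$. Next,
$$|u(w)-u(ws)|\le\varrho_m(w,ws)\le e^{-\eps(d(m,w)-1)}.$$

Suppose that $\chi_g(w)\ne\chi_g(ws)$. At one of the two points we have $u>1/8$, so that its Gromov product with $e$ is less than $\eps^{-1}\log8$. At one of the two points we have $u<1/4$. There $\varrho_m(g,-)>1/4$ by the triangle inequality, so that its Gromov product with $g$ is less than $\eps^{-1}\log4$. Gromov products are $1$-Lipschitz in each variable, so $D:=1+\eps^{-1}\log8$ will do.
\end{proof}

\subsection{}
For $f,h\in\calE$ and $|g|\ge n_0$ we define
$$Q(f,h)(g):=\sum_{y,y'\in\Gamma}\big(\chi_g(y)-\chi_g(y')\big)\,f(y)\,a(y^{-1}y')\,h(y'^{-1}g),$$
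and we set $Q(f,h)(g):=0$ for $|g|<n_0$. The proof of Proposition \ref{prop Q} below shows that the sum converges absolutely.

\begin{lemma}\label{lem equation}
For $z\in\bbH$ and $|g|\ge n_0$ we have $G_z(g)=Q(G_z,G_z)(g)$.
\end{lemma}

\begin{proof}
Let $R:=(A-z)^{-1}$, and let $\chi$ be the operator of multiplication by $\chi_g$. Then $R\chi-\chi R=R(\chi A-A\chi)R$. Compare the matrix entries at the place $(e,g)$.
\end{proof}

\subsection{}
We measure the size of $f$ around the sphere of radius $k$ by
$$Y_k(f):=\sum_ge^{-\eps\left||g|-k\right|}\,\|f(g)\|^2.$$

\begin{proposition}\label{prop Q}
There exists $C>0$ such that for all $f,h\in\calE$ and $n\ge n_0$ we have
$$\sum_{|g|=n}\|Q(f,h)(g)\|^2\le C\cdot Y_{\lfloor n/2\rfloor}(f)\cdot Y_{\lceil n/2\rceil}(h).$$
\end{proposition}

\begin{proof}
Put $k:=\lfloor n/2\rfloor$ and $l:=\lceil n/2\rceil$. Put $\omega(x):=e^{-N|x|}$, with $N$ so large that $\sum_x\omega(x)e^{|x|}<+\infty$. Define non-negative functions on $\Gamma$ by
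$$F(w):=\sum_y\|f(y)\|\,\omega(y^{-1}w),\qquad F'(w):=\sum_y\|h(y^{-1})\|\,\omega(y^{-1}w).$$
Right translation by $x$ changes the weight in $Y_k$ by a factor of at most $e^{\eps|x|}$. So Minkowski's inequality gives
\begin{equation}\label{eq smoothing}
Y_k(F)\le CY_k(f),\qquad Y_l(F')\le CY_l(h).
\end{equation}

Let $|g|=n$. The difference $|\chi_g(y)-\chi_g(y')|$ is at most the sum of $c_g(w)$ over the vertices $w$ of a geodesic from $y$ to $y'$. For such $w$ we have $\|a(y^{-1}y')\|\le C\omega(y^{-1}w)\omega(w^{-1}y')$. Therefore
$$\|Q(f,h)(g)\|\le C\sum_wc_g(w)\,F(w)\,F'(g^{-1}w).$$

For a non-negative function $\phi$ on $\Gamma$ and $x\in\Gamma$, put
$$U_\phi(x):=\sum_{w\,:\,(e|w)_x\le D}e^{-\eps d(x,w)}\phi(w)^2.$$
We apply the Cauchy--Schwarz inequality and Lemma \ref{lem cutoff}. In the factor containing $F'$ we translate by $g^{-1}$, which turns the condition $(g|w)_{m_g}\le D$ into $(e|g^{-1}w)_{g^{-1}m_g}\le D$. We get
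$$\|Q(f,h)(g)\|^2\le C\cdot U_F(m_g)\cdot U_{F'}(g^{-1}m_g).$$
The pair $(m_g,g^{-1}m_g)$ determines $g$, and its entries have lengths $k$ and $l$. Hence
$$\sum_{|g|=n}\|Q(f,h)(g)\|^2\le C\Big(\sum_{|x|=k}U_F(x)\Big)\Big(\sum_{|x|=l}U_{F'}(x)\Big).$$

Fix $w$. By hyperbolicity, a point $x$ with $(e|w)_x\le D$ lies within a bounded distance of a given geodesic from $e$ to $w$. So the number of such $x$ with $|x|=k$ is bounded independently of $w$ and $k$. Each of them satisfies $d(x,w)\ge\left||w|-k\right|$. Thus $\sum_{|x|=k}U_F(x)\le CY_k(F)$, and likewise for $F'$ and $l$. We conclude by \eqref{eq smoothing}.
\end{proof}

\subsection{}
Proposition \ref{prop Q} has two consequences. We write $1_{\ge n}$ and $1_{<n}$ for the operators of multiplication by the indicator functions of $\{|g|\ge n\}$ and $\{|g|<n\}$.

\begin{corollary}\label{cor tail}
The bilinear map $Q:\calE\times\calE\to\calE$ is bounded. For a fixed $f\in\calE$, the norm of the operator $h\mapsto1_{\ge n}\big(Q(f,h)+Q(h,f)\big)$ on $\calE$ tends to $0$ as $n\to+\infty$.
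\end{corollary}

\begin{proof}
Put $y_k(f):=e^{-\eps k/2}Y_k(f)$. We have
$$e^{-\eps k/2}e^{-\eps\left||g|-k\right|}\le e^{-\eps|g|/2}e^{-\eps\left||g|-k\right|/2},$$
and so $\sum_ky_k(f)\le C\|f\|_\calE^2$. By Proposition \ref{prop Q}, for $n\ge n_0$,
$$\|1_{\ge n}Q(f,h)\|_\calE^2\le C\sum_{j\ge n}y_{\lfloor j/2\rfloor}(f)\,y_{\lceil j/2\rceil}(h)\le C\Big(\sup_{k\ge\lfloor n/2\rfloor}y_k(f)\Big)\|h\|_\calE^2.$$
The same bound holds for $Q(h,f)$. The supremum is at most $C\|f\|^2_\calE$, and it tends to $0$ as $n\to+\infty$.
\end{proof}

\begin{corollary}\label{cor rigid}
Let $z\in\bbH$ and $h\in\calE$. Suppose that $a*h=zh$, and that $h(g)=Q(G_z,h)(g)+Q(h,G_z)(g)$ for $|g|\ge n_0$. Then $h=0$.
\end{corollary}

\begin{proof}
Suppose that $h\in\calE_\sigma$ for some $0<\sigma\le\eps/2$. Then $Y_k(h)\le e^{\sigma k}\|h\|_\sigma^2$, while $Y_k(G_z)\le\|G_z\|_0^2$. By Proposition \ref{prop Q} we have $\sum_{|g|=n}\|h(g)\|^2=O(e^{\sigma n/2})$, so that $h\in\calE_{2\sigma/3}$. Iterating, we find that $h\in\calE_\sigma$ for every $\sigma>0$.

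Fix $\xi\in\calK$ and put $\psi_\sigma(x):=e^{-\sigma|x|/2}h(x^{-1})\xi$. Then $\psi_\sigma\in\calH$. The equation $a*h=zh$ gives $A_\sigma\psi_\sigma=z\psi_\sigma$, where $A_\sigma$ has matrix entries $e^{\sigma(|y|-|x|)/2}a(x^{-1}y)$. By Schur's test,
$$\|A_\sigma-A\|\le\sum_g(e^{\sigma|g|/2}-1)\|a(g)\|,$$
and this is less than $\operatorname{Im}z$ for small $\sigma$. For such $\sigma$ the operator $A_\sigma-z$ is invertible, so $\psi_\sigma=0$.
\end{proof}

\section{Analytic continuation}

In this section we prove Claim \ref{clm regular}.

\subsection{}
Let $\mathcal V\subset\bbC^\times\times\calE$ be the set of pairs $(z,f)$ which satisfy
\begin{equation}\label{eq V}
a*f-zf=\delta,\qquad f*a-zf=\delta,\qquad1_{\ge n_0}f=Q(f,f).
\end{equation}
These equations are holomorphic, so $\mathcal V$ is closed. By Lemma \ref{lem equation}, it contains the graph of the map $z\mapsto G_z$ on $\bbH$.

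\begin{lemma}\label{lem compact}
For each $g\in\Gamma$, the map $\calE\to\calB(\calK)$ given by $f\mapsto(a*f*a)(g)$ is compact.
\end{lemma}

\begin{proof}
It is the sum over $x,y\in\Gamma$ of the maps $f\mapsto a(x)f(x^{-1}gy^{-1})a(y)$, and this sum converges in norm. Approximating $a(x)$ and $a(y)$ by operators of finite rank, we approximate each summand in norm by maps of finite rank.
\end{proof}

\begin{lemma}\label{lem finite dim}
In a neighbourhood of any of its points, $\mathcal V$ is an analytic subset of a finite-dimensional complex submanifold of $\bbC^\times\times\calE$.
\end{lemma}

\begin{proof}
Let $(z_0,f_0)\in\mathcal V$. Choose $n\ge n_0$ such that the operator in Corollary \ref{cor tail}, for $f=f_0$, has norm less than $1$. Define a holomorphic map to $\calE$ by
$$\Phi(z,f):=f-1_{<n}\big(z^{-2}(a*f*a-a)-z^{-1}\delta\big)-1_{\ge n}Q(f,f).$$
By \eqref{eq afa}, it vanishes on $\mathcal V$. Its derivative in $f$ at $(z_0,f_0)$ is
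$$h\mapsto h-1_{\ge n}\big(Q(f_0,h)+Q(h,f_0)\big)-z_0^{-2}\,1_{<n}(a*h*a).$$
By the choice of $n$ and Lemma \ref{lem compact}, this is the sum of an invertible operator and a compact one. So the full derivative of $\Phi$ at $(z_0,f_0)$ is Fredholm. Let $\Pi$ be a bounded projection onto its range.

By the implicit function theorem, the zero set of $\Pi\circ\Phi$ near $(z_0,f_0)$ is a finite-dimensional complex submanifold. It contains $\mathcal V$ locally. Inside it, $\mathcal V$ is the common zero set of a family of holomorphic functions, obtained by applying continuous linear functionals to \eqref{eq V}. Such a set is analytic.
\end{proof}

\subsection{}
We use two standard facts on germs of analytic sets \cite[\S\S5--6]{Ch}. A germ is a finite union of irreducible germs, each of pure dimension. An irreducible germ of dimension $1$ is parametrized bijectively by a holomorphic map from a disc.

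\begin{proof}[Proof (of Claim \ref{clm regular}).]
By \eqref{eq afa} and Lemma \ref{lem compact}, after passing to a subsequence, $G_{z_j}(g)$ converges for every $g$. The sequence is bounded in $\calE_{\eps/4}$, so its tails are uniformly small in $\calE=\calE_{\eps/2}$. Hence $G_{z_j}$ converges in $\calE$ to some $f_0$. The points $v_j:=(z_j,G_{z_j})$ converge to $v:=(E,f_0)$, which therefore lies in $\mathcal V$. Let $\mathcal M$ be the manifold provided by Lemma \ref{lem finite dim} at $v$. We may assume that all $v_j$ lie in $\mathcal M$.

We claim that near $v_j$ the set $\mathcal V$ coincides with the graph of $z\mapsto G_z$. Consider the tangent vectors $(\zeta,h)$ to $\mathcal M$ at $v_j$ which satisfy the linearization of \eqref{eq V}. By Corollary \ref{cor rigid}, such a vector with $\zeta=0$ vanishes. So these vectors form a space of dimension at most $1$. Hence, among the functions defining $\mathcal V$ in $\mathcal M$, there are $\dim\mathcal M-1$ whose differentials at $v_j$ are independent. Thus, near $v_j$, the set $\mathcal V$ lies in a smooth curve. It contains the graph, which is a smooth curve too, and the claim follows.

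Some irreducible component of the germ of $\mathcal V$ at $v$ contains infinitely many $v_j$. Since $v_j\neq v$, this component is not a point. By the previous paragraph it has dimension $1$. The function $z$ is not constant on it. So, for a suitable coordinate $t$ on the disc, it is parametrized by
$$t\mapsto(E+t^N,\Psi(t)),$$
with $N\ge1$ and $\Psi$ holomorphic.

Take a small $t_0$ which is mapped to one of the $v_j$. By the claim, $\Psi(t)=G_{E+t^N}$ for $t$ near $t_0$. Multiplying the coordinate by an $N$-th root of unity, we may assume that $0<\arg t_0<\pi/N$. Both sides are holomorphic on the part of the disc lying in this sector, so they agree there.
\end{proof}

\section{Proofs for Corollaries \ref{cor cayley} and \ref{cor manifolds}}

In this section we combine Theorem \ref{thm main} with known facts on the shape of the spectrum.

\subsection{}

\begin{lemma}\label{lem edge}
Let $A$ be a periodic operator. Suppose that $E:=\max\Spec(A)$ is non-zero and that $\int(E-t)^{-1}d\tau(t)<+\infty$. Then for some $\eta>0$ the interval $(E-\eta,E]$ lies in $\Spec(A)$, and the spectrum in it is purely absolutely continuous.
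\end{lemma}

\begin{proof}
By Claims \ref{clm bounded} and \ref{clm regular}, $E$ is regular. Choose $\eta$ such that $(E-\eta,E)$ is disjoint from $\Sigma$. By \eqref{eq regular ac}, the spectrum in $(E-\eta,E]$ is purely absolutely continuous. In particular $E$ is not an isolated point of $\Spec(A)$, so $(E-\eta,E)$ meets $\Spec(A)$. Now apply Theorem \ref{thm main}(2).
\end{proof}

\subsection{}\label{ssec cayley}

\begin{proof}[Proof (of Corollary \ref{cor cayley}).]
(1) The reduced $C^*$-algebra of a torsion-free hyperbolic group has no projections other than $0$ and $1$ \cite{Pu,MY}. So $\Spec(A)$ is an interval. It has positive length because $a$ is not a scalar, and Theorem \ref{thm main}(2) applies.

(2) We have $\rho=\max\Spec(A)$. Since $\Gamma$ is non-amenable, a theorem of Guivarc'h gives $\sum_k\rho^{-k}a^{*k}(e)<+\infty$ \cite[Theorem 7.8]{Wo}. By Abel summation, $(\rho-t)^{-1}$ is integrable against the spectral measure of $\delta_e$. The measure $\tau$ is $t^2$ times that measure, so Lemma \ref{lem edge} applies.
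\end{proof}

\subsection{}\label{ssec manifolds}

\begin{proof}[Proof (of Corollary \ref{cor manifolds}).]
The group $\Gamma:=\pi_1(M)$ is hyperbolic and torsion-free. Let $\Omega$ be a relatively compact fundamental domain in the universal cover $\widetilde M$. With $\calK:=L^2(\Omega)$ we have $L^2(\widetilde M)=\ell^2(\Gamma;\calK)$.

Put $A:=e^{-H}$, and let $k_t$ be the heat kernel of $H$. Then $a(g)$ is the integral operator on $\Omega$ with kernel $k_1(x,gy)$. We have the Gaussian bound $|k_1(x,y)|\le Ce^{-d(x,y)^2/C}$ in terms of the Riemannian distance. For $V=0$ this is \cite{CLY}, and the general case follows from the Feynman--Kac formula. Since orbit maps are quasi-isometries, $A$ is a periodic operator. Statements on its spectrum transfer to $H$ by the analytic diffeomorphism $t\mapsto e^{-t}$.

(1) The first assertion is now Theorem \ref{thm main}(1). By the Baum--Connes conjecture for $\Gamma$ \cite{MY} and Atiyah's $L^2$-index theorem, projections in matrix algebras over $C_r^*(\Gamma)$ have integral traces. By Sunada's theorem \cite{Su}, it follows that $\Spec(H)$ is a locally finite union of closed intervals and points. Theorem \ref{thm main}(2) gives the second assertion.

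(2) Here $E=e^{-\lambda_0}$ and $\int t^jd\tau(t)=\int_\Omega k_{j+2}(x,x)\,dx$. Ledrappier and Lim \cite{LL} prove that $k_t(x,x)=O(t^{-3/2}e^{-\lambda_0t})$ as $t\to+\infty$. The bound is uniform in $x\in\Omega$ by the parabolic Harnack inequality. Hence
$$\int\frac{d\tau(t)}{E-t}=\sum_{j\ge0}E^{-j-1}\int t^jd\tau(t)<+\infty,$$
and Lemma \ref{lem edge} applies.
\end{proof}

\section{The case of surface groups}\label{sec surface}

In this section we prove Theorem \ref{thm surface}. We take $\calK=\bbC$, we put $n:=4\gamma\ge12$, and we let
$$\Gamma=\langle a_1,b_1,\ldots,a_\gamma,b_\gamma\ |\ [a_1,b_1]\cdots[a_\gamma,b_\gamma]\rangle.$$
Let $S_+:=\{a_1,b_1,\ldots,a_\gamma,b_\gamma\}$, $S:=S_+\cup S_+^{-1}$ and $a:=\sum_{s\in S}s\in\bbC[\Gamma]$.

\subsection{}
Put $\Lambda:=\Gamma\times\Gamma$, with length $|(x,y)|:=|x|+|y|$. We define $\|-\|_\sigma$ on functions on $\Lambda$ by the same formula as on $\Gamma$. We write $x\otimes y$ for the basis vector of $\ell^2(\Lambda)$ at $(x,y^{-1})$. Then $\ell^2(\Lambda)$ is a $\bbC[\Gamma]$-bimodule, with $g(x\otimes y)h=gx\otimes yh$. This action is left translation by $(g,h^{-1})$.

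\begin{claim}\label{clm derivation}
There exist $\sigma_0\in(0,1]$, $C>0$ and a derivation $\partial:\bbC[\Gamma]\to\ell^2(\Lambda)$ such that $\partial a=e\otimes e$ and
$$\|\partial f\|_\sigma\le C\sigma^{-1/2}\|f\|_{\sigma/2}\qquad\textnormal{for all }f\in\bbC[\Gamma]\textnormal{ and }0<\sigma\le\sigma_0.$$
\end{claim}

\begin{proof}[Proof (of Theorem \ref{thm surface} given Claim \ref{clm derivation}).]
Extend $\partial$ to $\calE_{\sigma/2}$ by continuity. For large $|z|$ we have $G_z=-\sum_kz^{-k-1}a^k$. Since $\partial(a^k)=\sum_{i+j=k-1}a^i\otimes a^j$, we obtain
$$\partial G_z=-G_z\otimes G_z.$$
Both sides are holomorphic in $z$, so this holds for all $z\in\bbH$. Taking norms,
$$\|G_z\|_\sigma^2\le C\sigma^{-1/2}\|G_z\|_{\sigma/2}.$$

Fix $z$ and put $\mu(\sigma):=\sigma^{1/2}\|G_z\|_\sigma$. The last inequality reads $\mu(\sigma)^2\le\sqrt2\,C\mu(\sigma/2)$. The supremum of $\mu$ on $(0,\sigma_0]$ is finite because $G_z\in\ell^2(\Gamma)$, so it is at most $\sqrt2\,C$. Thus
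$$\|G_z\|^2_\sigma\le2C^2/\sigma\qquad\textnormal{for all }z\in\bbH\textnormal{ and }0<\sigma\le\sigma_0.$$
Taking $\sigma:=\sigma_0/r$ gives (1).

In particular, $\|G_z\|_{\eps/4}$ is bounded on $\bbH$. By Claim \ref{clm regular}, every $E\ne0$ is regular. So is $E=0$, as we see by applying that claim to the periodic operator $A+1$. Hence $\Sigma$ is discrete. It is closed and contained in $\Spec(A)$, so it is finite. Now (2) follows from the description of spectral measures near a regular point in the proof of Theorem \ref{thm main}.
\end{proof}

\subsection{}
We reduce Claim \ref{clm derivation} to the surjectivity of a matrix over $\bbC[\Lambda]$. Write the relator as a word $t_1\cdots t_n$ in $S$, and put $p_i:=t_1\cdots t_i\in\Gamma$. For $s\in S_+$ let $i=i(s)$ and $j=j(s)$ be the indices with $t_i=s$ and $t_j=s^{-1}$. Define $L:\ell^2(\Lambda)^{S_+}\to\ell^2(\Lambda)^2$ by
$$L(X):=\Big(\sum_{s\in S_+}\big(X_s-s^{-1}X_ss^{-1}\big),\ \sum_{s\in S_+}\big(p_{i-1}X_sp_i^{-1}-p_jX_sp_{j-1}^{-1}\big)\Big).$$
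The assignment $\partial s:=X_s$ defines a derivation on the group algebra of the free group on $S_+$, with $\partial(s^{-1})=-s^{-1}X_ss^{-1}$. The two components of $L(X)$ are its values on $a$ and on the relator. The derivation descends to $\bbC[\Gamma]$ if the second component vanishes.

\begin{claim}\label{clm gap}
We have $\|L^*\xi\|\ge(3-\sqrt8)\|\xi\|$ for all $\xi\in\ell^2(\Lambda)^2$.
\end{claim}

\begin{proof}[Proof (of Claim \ref{clm derivation} given Claim \ref{clm gap}).]
Put $K:=\|LL^*\|$. By Claim \ref{clm gap} we have $\|1-LL^*/K\|\le\theta$ for some $0<\theta<1$. Put
$$X:=K^{-1}\sum_{k\ge0}L^*(1-LL^*/K)^k(e\otimes e,0).$$
Then $L(X)=(e\otimes e,0)$, so $X$ defines a derivation $\partial$ on $\bbC[\Gamma]$ with $\partial a=e\otimes e$.

The formula for $X$ shows that for $t\in S$ we can write $\partial t=\sum_kZ_{t,k}$, as follows. Each $Z_{t,k}\in\bbC[\Lambda]$ is supported in a ball of radius $R_k\le C(k+1)$. Its norm as a left convolution operator on $\ell^2(\Lambda)$, which equals its norm as a right convolution operator, is at most $C\theta^k$. Decomposing a function $F$ on $\Lambda$ into its restrictions to spheres, we get
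$$\|F*Z_{t,k}\|_\sigma^2\le C(2R_k+1)e^{\sigma R_k}\theta^{2k}\|F\|_\sigma^2.$$
So there is $\sigma_0\in(0,1]$ such that $\|F*\partial t\|_\sigma\le C\|F\|_\sigma$ for all $\sigma\le\sigma_0$.

Choose a geodesic word for each $g\in\Gamma$. By the Leibniz rule, $\partial g=\sum x(\partial t)y$, the sum being over the $|g|$ ways of writing this word as $x\,t\,y$ with $t\in S$. Note that $x(\partial t)y=(x\otimes y)*\partial t$. Therefore $\partial f=\sum_{t\in S}F_t*\partial t$, where the coefficient of $x\otimes y$ in $F_t$ is $f(xty)$ if $x\,t\,y$ is such a decomposition, and is $0$ otherwise. Finally,
$$\sum_t\|F_t\|_\sigma^2=\sum_g|g|\,e^{-\sigma(|g|-1)}|f(g)|^2\le C\sigma^{-1}\|f\|_{\sigma/2}^2.\qedhere$$
\end{proof}

\subsection{}
It remains to prove Claim \ref{clm gap}. The Cayley complex of $\Gamma$ is the tiling of the plane by $n$-gons, $n$ at each vertex. To each of its edges we attach a \emph{square}, whose four \emph{corners} are the two ends of the edge and the centres of the two adjacent faces. These squares tile the plane, $n$ at each corner, and so they form a CAT(0) square complex.

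Define the height of a corner to be its distance from a fixed corner in the $1$-skeleton of this complex. That graph is median \cite{Che}, which gives two facts:
\begin{itemize}
\item The heights around any square are $k,k+1,k+2,k+1$ for some $k$. We call its lowest corner its \emph{bottom}.
\item Any two edges which descend from the same corner lie in a common square.
\end{itemize}
So at most two edges descend from any corner, and if there are two then they are consecutive. Call a corner \emph{simple} if exactly one edge descends from it. A simple corner is a non-bottom corner of exactly $2$ squares, and any corner is a non-bottom corner of at most $3$ squares.

\begin{lemma}\label{lem simple}
Every square has a simple corner adjacent to its bottom.
\end{lemma}

\begin{proof}
Let $o$ be the bottom and let $c_1,c_2$ be the adjacent corners. Suppose that $c_1$ is not simple. Then $c_1$ is the highest corner of the other square containing the edge $oc_1$. So the second edge of that square at $o$ descends from $o$. If $c_2$ is not simple either, we obtain in the same way another edge descending from $o$. Around $o$, these two edges are separated by $oc_1$ and $oc_2$ on one side, and by $n-4>0$ edges on the other. So they are not consecutive, which is impossible.
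\end{proof}

\begin{proof}[Proof (of Claim \ref{clm gap}).]
For $\xi=(\alpha,\beta)$ we have
$$(L^*\xi)_s=\alpha-s\alpha s+p_{i-1}^{-1}\beta p_i-p_j^{-1}\beta p_{j-1}.$$
Write $\alpha=\sum_uu^{-1}\otimes\alpha_u$ and $\beta=\sum_ww^{-1}\otimes\beta_w$, with $\alpha_u,\beta_w\in\ell^2(\Gamma)$. We attach $\alpha_u$ to the vertex $u$ of the Cayley complex, and $\beta_w$ to the face with vertices $wp_1,\ldots,wp_n$. In this way $\xi$ becomes a family $(\xi_c)$ of vectors in $\ell^2(\Gamma)$ indexed by the corners.

The coefficient of $u^{-1}$ in the first tensor factor of $(L^*\xi)_s$ is a sum of four terms. They are obtained by applying unitary operators to
$$\alpha_u,\qquad\alpha_{us},\qquad\beta_{up_{i-1}^{-1}},\qquad\beta_{up_j^{-1}}.$$
These vectors sit at the four corners of the square attached to the edge from $u$ to $us$. Thus $L^*\xi$ is a family indexed by the squares, and its member at a square is a sum of unitary images of the $\xi_c$ over the corners $c$ of that square. Write $L^*=B+B'$, where $B$ retains only the term at the bottom of each square.

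Each corner is the bottom of at least $n-3\ge9$ squares, so $\|B\xi\|^2\ge9\|\xi\|^2$.

To bound $B'$, mark in each square one simple corner adjacent to its bottom, using Lemma \ref{lem simple}. Since $\frac14+\frac38+\frac38=1$, we have
$$\|v_1+v_2+v_3\|^2\le4\|v_1\|^2+\tfrac83\|v_2\|^2+\tfrac83\|v_3\|^2.$$
We apply this in each square, with $v_1$ the term at the marked corner, and sum over the squares. If $c$ is simple, $\|\xi_c\|^2$ appears with total coefficient at most $2\cdot4=8$. Otherwise $c$ is never marked, and the total coefficient is at most $3\cdot\frac83=8$. Hence $\|B'\xi\|^2\le8\|\xi\|^2$, and the claim follows.
\end{proof}

\end{document}
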